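\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathbb G}
\newcommand{\D}{\mathcal D}
\newcommand{\Err}{\mathcal E}
\newcommand{\Res}{\mathcal R}
\newcommand{\en}{\mathfrak e}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Spin-wave theory for the symmetric exclusion process\\ biased towards high activity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

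\begin{abstract}
We consider the symmetric simple exclusion process in dimension $d\le3$, with trajectories weighted by a factor $e^s$ per jump. The volume is sent to infinity before the bias $s>0$ is sent to zero. We compute the dynamical free energy up to $o(s^{1+d/2})$ and find the singularity predicted by Jack, Thompson and Sollich. Equivalently, linear spin-wave theory gives the ground state energy of the spin-$\frac12$ easy-plane XXZ model near its ferromagnetic point, at any non-saturated magnetisation, up to and including the Lee--Huang--Yang term. We also prove that the density fluctuations on the scale $s^{-1/2}$ become Gaussian, with the predicted hyperuniform structure factor, and that they relax with the Bogoliubov dispersion relation.
\end{abstract}

\section{Introduction}

A lattice gas at equilibrium usually has short range correlations. This changes if one only retains trajectories along which the particles jump more often than they typically do. Jumps are most frequent when the particles are evenly spread, and long wavelength density modes relax slowly. A weak bias on the number of jumps therefore has a strong effect on these modes, and is expected to suppress them.

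In dimension one, Appert-Rolland, Derrida, Lecomte and van Wijland \cite{ADLW} computed the generating function of the number of jumps, or \emph{activity}, of the Symmetric Simple Exclusion Process (SSEP). They found a singularity $s^{3/2}$ in the bias $s$. Jack, Thompson and Sollich \cite{JTS} then used fluctuating hydrodynamics to make two predictions in general dimension, for an infinite system at small bias.
\begin{itemize}
\item The dynamical free energy has a singular part of order $s^{1+d/2}$, with a logarithmic correction when $d$ is even.
\item On the length scale $s^{-1/2}$ the biased system is \emph{hyperuniform}: its structure factor is an explicit function which vanishes linearly at small wave vectors.
\end{itemize}
These predictions come from a quadratic expansion of a formal path integral. They concern fluctuations of central limit size in an infinite system, and are not accessible to hydrodynamic large deviation principles.

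\medskip

The same question arises in quantum magnetism. The biased generator is, up to constants and a sign, the spin-$\frac12$ XXZ Hamiltonian with anisotropy $e^{-s}$, and the quadratic expansion is linear spin-wave theory \cite{HP,Dyson}. In dimension one the ground state energy is known from the Bethe ansatz \cite{YY}. At fixed spin and at the isotropic point, the spin-wave free energy has been justified in dimension three by Correggi, Giuliani and Seiringer \cite{CGS}, in dimension one by Napi\'orkowski and Seiringer \cite{NS}, and in dimension two by \cite{NS} and Klippel \cite{Klippel}. There the ground states are explicit and the dispersion is quadratic. With an easy-plane anisotropy the ground state is no longer explicit, the dispersion is linear, and spin waves have a zero-point energy.

This zero-point energy is the analogue of the Lee--Huang--Yang correction for the Bose gas \cite{LHY}. That correction has been established for weak interactions at high density \cite{GS} and for dilute gases \cite{YauYin,FS}, most recently as an upper bound for hard spheres \cite{BBCOS}. The momentum distribution of the dilute gas is the subject of \cite{OAI}, and the leading order for dilute lattice bosons is obtained in \cite{MNW}. In all these works the gas is dilute or the interaction is soft. Here a fixed fraction of the sites is occupied by particles with a hard core. To our knowledge, neither prediction of \cite{JTS} had been proven in dimension two or three.

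\medskip

We prove both predictions for the SSEP in dimensions $d\le3$, at every density (Theorems~\ref{theo_energy} and~\ref{theo_fluct}). The proof compares the ground state with a function of Jastrow type \cite{Jastrow}, whose square is the density of a discrete Gaussian measure. Its kernel solves a Riccati equation which cancels the two-point terms. Reference measures of this kind, with a kernel tuned by a non-linear equation, were used for the boundary driven SSEP by Bodineau and Dagallier \cite{BD}. We write the Hamiltonian as a sum of squares plus a remainder, as was done for the Bose gas by Brooks \cite{Brooks}, and average over translates of a box as in \cite{CLY}.

Two points are specific to the present problem. First, the exclusion rule turns a contact interaction into a nearest neighbour one. The resulting couplings are not constant near the boundary of a box, but only their sum matters, and this sum is a trace. Secondly, the remainder is controlled by combining a two-block estimate with an $\mathbb L^4$ bound on ground states, obtained by the argument of Gross \cite{Gross}.

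\medskip

Section~\ref{sec_results} contains the model and the statements. The sum of squares and the estimate of its remainder are in Section~\ref{sec_main}. The energy is bounded from below in Section~\ref{sec_lower} and from above in Section~\ref{sec_upper}. Fluctuations are treated in Section~\ref{sec_fluct}. Elementary computations on the spin-wave integral are postponed to Appendix~\ref{app}.

\section{Notations and results}\label{sec_results}

\subsection{The microscopic model}

Fix $d\in\{1,2,3\}$ and $\rho\in(0,1)$. Let $\T_N=(\Z/N\Z)^d$, and let $(n_N)$ be integers with $n_N/N^d\to\rho$. For a function $F$ of a configuration $\eta\in\{0,1\}^{\T_N}$, let $T_{xy}F$ be obtained by exchanging $\eta_x$ and $\eta_y$. Each nearest neighbour edge is given one orientation, and in a sum over edges $x,y$ always denote the endpoints of $e=(x,y)$. The SSEP has generator $-\D_N$, where $\D_N=\sum_e(1-T_e)$. It is started from the uniform measure on configurations with $n_N$ particles.

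Let $\nu$ be the Bernoulli product measure of density $\rho$, and set:
\[
\chi=\rho(1-\rho),\qquad \omega_x=\frac{\eta_x-\rho}{\sqrt\chi},\qquad \theta=\frac{1-2\rho}{\sqrt\chi},\qquad m_e=\frac\theta2(\omega_x+\omega_y)-\omega_x\omega_y .
\]
Then:
\begin{equation}\label{eq_omega}
\omega_x^2=1+\theta\omega_x,\qquad (\omega_x-\omega_y)^2=2(1+m_e).
\end{equation}

Let $\mathcal A_T$ be the number of particle jumps up to time $T$. For $s>0$, the \emph{dynamical free energy} is:
\[
\Lambda_N(s)=\frac1{N^d}\lim_{T\to\infty}\frac1T\log\E\big[e^{s\mathcal A_T}\big].
\]
The limit is the top eigenvalue of the tilted generator $-e^s\D_N+(e^s-1)\sum_e(\eta_x-\eta_y)^2$. By \eqref{eq_omega} this operator equals $-e^sH_N+2d\chi(e^s-1)(N^d+\theta\sum_x\omega_x)$, where:
\begin{equation}\label{eq_H}
H_N=\D_N+\gamma\sum_e\omega_x\omega_y,\qquad \gamma=2\chi(1-e^{-s}).
\end{equation}
Let $N^d\en_N(s)$ be the lowest eigenvalue of $H_N$ with $n_N$ particles. Thus:
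\begin{equation}\label{eq_Lambda}
\Lambda_N(s)=2d\chi(e^s-1)-e^s\en_N(s)+o_N(1).
\end{equation}
In terms of spin-$\frac12$ operators with $S^3_x=\eta_x-\frac12$, and up to a function of the particle number,
\[
H_N=-2\sum_e\big(S^1_xS^1_y+S^2_xS^2_y+e^{-s}S^3_xS^3_y\big).
\]

By the Perron--Frobenius theorem, the ground state $\Psi_N$ with $n_N$ particles is unique, positive, and invariant under the symmetries of $\T_N$. We normalise it in $\mathbb L^2(\nu)$. Weight trajectories on $[-T,T]$ by $e^s$ per jump and let $T\to\infty$. The result is the \emph{biased process}: the stationary chain, reversible for $\mu=\Psi_N^2\nu$, which exchanges the endpoints of $e$ at rate $e^s\,T_e\Psi_N/\Psi_N$. Its expectation is denoted by $\E_{N,s}$.

\subsection{Heuristics}

The following computation is not used in the proofs. Let $A$ be minus the lattice Laplacian, with symbol:
\[
\eps(k)=2d-2v(k),\qquad v(k)=\sum_{i=1}^d\cos k_i .
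\]
Take $\psi=\exp(-\frac12\omega\cdot U\omega)$. Expand $H_N\psi/\psi$ to second order in $\nabla U$, and replace $m_e$ by its mean $0$. The terms quadratic in $\omega$ cancel if $AU+UAU$ has symbol $\gamma v$. The remaining constant is the spin-wave energy:
\begin{equation}\label{eq_sw}
\en_{\rm sw}(\gamma)=\frac12\int_{[-\pi,\pi]^d}\Big(\sqrt{\eps(k)^2+4\gamma v(k)\eps(k)}-\eps(k)\Big)\frac{dk}{(2\pi)^d}.
\end{equation}
Under $\psi^2\nu$ the field $\omega$ should have covariance $(1+2U)^{-1}$, and it should relax with the operator $A(1+2U)$. After rescaling $k=\sqrt s\,q$, this leads to:
\begin{equation}\label{eq_S}
\Omega_\infty(q)=|q|\sqrt{|q|^2+8d\chi},\qquad S(q)=\chi\,\frac{|q|^2}{\Omega_\infty(q)}=\frac{\chi|q|}{\sqrt{|q|^2+8d\chi}}.
\end{equation}

\subsection{Main results}

\begin{theorem}\label{theo_energy}
There are $C,s_0>0$, depending only on $d$ and $\rho$, such that for $s\in(0,s_0)$:
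\[
\limsup_{N\to\infty}\big|\en_N(s)-\en_{\rm sw}(\gamma)\big|\le C\,s^{1+\frac d2+\frac1{400}}.
\]
\end{theorem}

The exponent $1/400$ is not optimised. Expanding \eqref{eq_sw} gives the singularity.

\begin{corollary}\label{coro}
Let $\Lambda(s)$ be any limit point of $\Lambda_N(s)$ as $N\to\infty$. As $s\downarrow0$,
\[
\Lambda(s)-2d\chi(e^s-1)=
\begin{cases}
\dfrac{2^{7/2}}{3\pi}(\chi s)^{3/2}+o(s^{3/2}),& d=1,\\[2mm]
\dfrac4\pi(\chi s)^2\log\dfrac1s+O(s^2),& d=2,\\[2mm]
(36G_0-6)(\chi s)^2-\dfrac{192\sqrt6}{5\pi^2}(\chi s)^{5/2}+o(s^{5/2}),& d=3,
\end{cases}
\]
where $G_0=(2\pi)^{-3}\int_{[-\pi,\pi]^3}\eps(k)^{-1}dk$.
\end{corollary}

The first line is Equation (57) of \cite{ADLW}, recovered here without integrability. The last term of the third line is the Lee--Huang--Yang correction.

For real $f\in C_c^\infty(\R^d)$, let $\hat f(q)=\int f(x)e^{-iq\cdot x}dx$ and define the fluctuation field:
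\[
\mathcal Y_t(f)=s^{d/4}\sum_xf(\sqrt s\,x)\big(\eta_x(t/s)-\rho\big).
\]
Below, a quantity $a_{N,s}$ is said to converge to $a$ if $\lim_{s\downarrow0}\limsup_{N\to\infty}|a_{N,s}-a|=0$.

\begin{theorem}\label{theo_fluct}
For real $f,f'\in C_c^\infty(\R^d)$ and $t\in\R$,
\[
\E_{N,s}\big[\mathcal Y_t(f)\mathcal Y_0(f')\big]\longrightarrow\int_{\R^d}\hat f(q)\overline{\hat f'(q)}\,S(q)\,e^{-|t|\Omega_\infty(q)}\frac{dq}{(2\pi)^d}.
\]
Moreover, $\mathcal Y_0(f)$ converges in law to the centred Gaussian variable with the corresponding variance.
\end{theorem}

These are Equations (5) and (12) of \cite{JTS} for the SSEP. For the XXZ model, the theorem says that the longitudinal dynamic structure factor concentrates on the Bogoliubov dispersion relation $\Omega_\infty$.

\subsection{Conclusion and perspectives}

The order of limits in Theorem~\ref{theo_fluct} is the one in which the prediction is derived in \cite{JTS}. Hyperuniformity is also expected at fixed $s>0$, for wave vectors much smaller than $\sqrt s$. We do not prove this, and we make no claim about long range order. The predictions of \cite{JTS} concern general diffusive systems, whereas our proof uses the explicit form of the SSEP. Finally, for $d\ge4$ the singular term is hidden behind corrections of order $s^3$, which we do not compute.

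\section{Main ingredient: a sum of squares}\label{sec_main}

\subsection{Scales and notations}

Throughout, $s$ is small. We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of $s$ and $N$. Constants are uniform for $\rho$ in compact subsets of $(0,1)$. Define:
\[
R=s^{-1/2},\quad \ell=\lceil R^{1.01}\rceil,\quad K=\ell/R,\quad r=R^{4/5},\quad \delta=R^{-d/4},\quad \zeta=R^{-d-2}K^{-1/2}.
\]
Thus $\gamma$ is of order $R^{-2}$, and $\zeta$ is of the order of the error in Theorem~\ref{theo_energy}. Let $G=\ell,\ \log\ell,\ 1$ for $d=1,2,3$ respectively, and $\alpha^2=R^{-4}G$. Checking each dimension gives $R^{-d-2}\lesssim\alpha^2=o(R^{-2})$, and:
\begin{equation}\label{eq_small}
K^8\alpha^2\big(r\alpha+r^{-d/2}\big)+\frac{K^{12}R^2\alpha^4}{\delta}+\frac{\delta}{R^2r^d}+\frac{\alpha^2}\ell+\Big(\frac1{R^2\ell}+\alpha^2\Big)\Big(\frac G{R^2}+\frac{K^8}{R^d}\Big)\lesssim\zeta .
\end{equation}

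We work in the box $B=\{1,\dots,\ell\}^d$. Unless stated otherwise, sums run over the sites and edges of $B$, and $\D=\sum_e(1-T_e)$. For a real function $\Psi$ normalised in $\mathbb L^2(\nu)$ and an operator $O$, write $\av O=\nu(\Psi\,O\Psi)$. Functions act by multiplication. The norm of $\mathbb L^p(\nu)$ is $\|\cdot\|_p$. For vectors indexed by sites or edges, $|\cdot|$ is the Euclidean norm, $|\cdot|_p$ the $\ell^p$ norm, and a dot the scalar product.

Set $(\nabla h)_e=h_x-h_y$, and let $A=\nabla^{\mathsf T}\nabla$ be the Neumann Laplacian of $B$. Its orthonormal eigenvectors $\mathsf v_k$ are proportional to $\prod_i\cos(k_i(x_i-\frac12))$, with $k\in\frac\pi\ell\{0,\dots,\ell-1\}^d$. Let $A^\circ$ be the Dirichlet Laplacian of $B^\circ=\{2,\dots,\ell-1\}^d$. Its eigenvectors, also written $\mathsf v_k$ and extended by zero to $B$, are proportional to $\prod_i\sin(k_i(x_i-1))$, with $k\in\frac\pi{\ell-1}\{1,\dots,\ell-2\}^d$. Functions of $A^\circ$ are extended by zero as well.

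In both cases the eigenvalues are $\eps_k=\eps(k)$, and the vectors $\mathsf e_k=\eps_k^{-1/2}\nabla\mathsf v_k$ ($k\ne0$) are orthonormal. All entries of $\mathsf v_k$ and $\mathsf e_k$ are $O(|B|^{-1/2})$. Since $\eps(k)$ is comparable to $|k|^2$, for $1\le t\le\ell$:
\begin{equation}\label{eq_sums}
\frac1{|B|}\sum_{k\ne0}\frac1{\eps_k}\lesssim G,\qquad \frac1{|B|}\sum_{k\ne0}\frac1{\eps_k^2}\lesssim\ell^{4-d},\qquad \frac1{|B|}\sum_k\frac1{(1+t^2\eps_k)^2}\lesssim t^{-d}.
\end{equation}
Let $\Pi_0$ be the orthogonal projection on constant vectors, and $P=e^{-r^2A}$. The matrix $P$ is symmetric and stochastic, and its rows have norm $O(r^{-d/2})$.

For $w,\eps>0$, let $u_w(\eps)$ be the positive solution of $\eps u(1+u)=w$, and set:
\begin{equation}\label{eq_J}
j_w(\eps)=\eps u_w(\eps)^2,\qquad J(w)=\int_{[-\pi,\pi]^d}j_w(\eps(k))\frac{dk}{(2\pi)^d},\qquad \en_*=-J(d\gamma)+\frac{d\gamma^2}2 .
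\end{equation}
The function $j_w(\eps)$ increases in $w$ and decreases in $\eps$. It is at most $\min(w,w^2/\eps)$, and we set $j_w(0)=w$. The next lemma is proven in Appendix~\ref{app}.

\begin{lemma}\label{lem_J}
For $w,w'$ of order $R^{-2}$, one has $J(w)\lesssim\alpha^2$ and $|J(w)-J(w')|\lesssim R^2\alpha^2|w-w'|$. For both boundary conditions, $|B|^{-1}\sum_kj_w(\eps_k)=J(w)+O(\zeta)$. Finally, $\en_{\rm sw}(\gamma)=\en_*+O(\zeta)$.
\end{lemma}

\subsection{The identity}

A matrix $X$ is called \emph{admissible} if $X=u(A)$ or $X=u(A^\circ)$, with $|\eps u(\eps)|\lesssim R^{-2}$. Given such an $X$, let $a=\nabla X$ and:
\begin{align*}
\varphi_e&=\sum_{z\notin e}a_{ez}\omega_z,&\bar\varphi_e&=a_{ex}\omega_x+a_{ey}\omega_y,& b_e&=(\omega_x-\omega_y)\varphi_e,\\
\gamma_e&=a_{ex}-a_{ey},& D_e&=1-T_e+b_e,&\Phi_x&=\alpha+\sum_{e\ni x}|\varphi_e|.
\end{align*}
Note that $\gamma_e=(\nabla X\nabla^{\mathsf T})_{ee}$, so that $\sum_e\gamma_e=\Tr(AX)$.

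\begin{lemma}\label{lem_kernel}
The rows and columns of $a$ have norm $O(\alpha)$, and $|ah|_4\lesssim R^{-2}\ell^{1-d/4}|h|$ for all $h\in\R^B$.
\end{lemma}

\begin{proof}
One has $a=\sum_{k\ne0}\sqrt{\eps_k}\,u(\eps_k)\,\mathsf e_k\mathsf v_k^{\mathsf T}$. The squared norm of a row or a column is thus $O(|B|^{-1}\sum_k\eps_ku(\eps_k)^2)=O(\alpha^2)$. Interpolating between $\ell^2\to\ell^2$ and $\ell^1\to\ell^\infty$ gives $|\sum_kc_k\mathsf e_k|_4\lesssim|B|^{-1/4}|c|_{4/3}$. By H\"older's inequality, $|ah|_4\lesssim R^{-2}|h|\,(|B|^{-1}\sum_{k\neq0}\eps_k^{-2})^{1/4}$, and we conclude with \eqref{eq_sums}.
\end{proof}

To describe error terms, we measure how much a function $F$ depends on the site $x$ by:
\[
[F]_x=\max_{z\in B}|T_{xz}F|+r^{d/2}\sum_zP_{xz}|T_{xz}F-F|,\qquad T_{xx}=\mathrm{Id}.
\]
This is a function of the configuration. It is subadditive, and $[FF']_x\le[F]_x[F']_x$. By Lemma~\ref{lem_kernel} and the bound on the rows of $P$:
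\begin{equation}\label{eq_bracket}
[\omega_y]_x\lesssim1\quad(y\ne x),\qquad [\varphi_e]_x\lesssim\Phi_x\quad(e\ni x).
\end{equation}

\begin{definition}
A \emph{remainder} is a function $\sum_x\omega_xF_x$ such that, at every configuration, $\sum_x[F_x]_x^2\lesssim K^d\sum_x\Phi_x^4$. The letter $\Err$ denotes a remainder, which may change from line to line.
\end{definition}

In particular, $\sum_xh_x\omega_x$ is a remainder if $|h|_\infty\lesssim\alpha^2$.

\begin{proposition}\label{prop_identity}
For every admissible $X$:
\begin{equation}\label{eq_identity}
\D+\sum_e\gamma_e\omega_x\omega_y=\frac12\sum_eD_e^2-\omega\cdot(AX+XAX)\omega+\sum_x(AX)_{xx}\omega_x^2+\sum_e(a_{ex}^2+a_{ey}^2)+\Err .
\end{equation}
\end{proposition}

\begin{proof}
The operator $T_e$ is a symmetric involution which anticommutes with $b_e$. Hence $D_e$ is symmetric and:
\begin{equation}\label{eq_square}
\tfrac12D_e^2=1-T_e+b_e+\tfrac12b_e^2 .
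\end{equation}
Write $\varphi_e=(a\omega)_e-\bar\varphi_e$. Since $(\omega_x-\omega_y)\bar\varphi_e=a_{ex}\omega_x^2-a_{ey}\omega_y^2-\gamma_e\omega_x\omega_y$, summing over edges gives:
\begin{equation}\label{eq_sumb}
\sum_eb_e=\omega\cdot AX\omega-\sum_x(AX)_{xx}\omega_x^2+\sum_e\gamma_e\omega_x\omega_y .
\end{equation}
Next, by \eqref{eq_omega}:
\[
\tfrac12b_e^2=(a\omega)_e^2-(a_{ex}^2+a_{ey}^2)+\Big\{m_e\varphi_e^2-2\varphi_e\bar\varphi_e-\big(\bar\varphi_e^2-a_{ex}^2-a_{ey}^2\big)\Big\}.
\]
The bracket is the sum of
\[
\omega_x\Big(\tfrac12(\theta-\omega_y)\varphi_e^2-2a_{ex}\varphi_e-\theta a_{ex}^2-a_{ex}a_{ey}\omega_y\Big)
\]
and of the same expression with $x,y$ exchanged. By \eqref{eq_bracket}, its sum over $e$ is a remainder. Finally, $|a\omega|^2=\omega\cdot XAX\omega$.
\end{proof}

\subsection{Size of the remainders}

The first estimate is a quantitative two-block estimate (see \cite[Chapter 5]{KL} for the classical one). Define:
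\[
\Xi=r^2\D+|B|r^{-d}+|P\omega|^2 .
\]

\begin{lemma}\label{lem_replace}
For any functions $F_x$ and any real normalised $\Psi$, possibly depending on sites outside $B$:
\[
\Big|\Big\langle\sum_x\omega_xF_x\Big\rangle\Big|\lesssim\Big\langle\sum_x[F_x]_x^2\Big\rangle^{1/2}\av\Xi^{1/2}.
\]
\end{lemma}

\begin{proof}
Write $\omega_x=(P\omega)_x+\sum_zP_{xz}(\omega_x-\omega_z)$. The function $O=\frac12(\omega_x-\omega_z)(F_x+T_{xz}F_x)$ is odd under $T_{xz}$. Therefore $\nu(O\Psi\,T_{xz}\Psi)=0$, and:
\[
|\av O|=\big|\nu\big(O\Psi\,(1-T_{xz})\Psi\big)\big|\lesssim\av{[F_x]_x^2}^{1/2}\|(1-T_{xz})\Psi\|_2 .
\]
The part of $F_x$ which is odd under $T_{xz}$ contributes $O(r^{-d/2}\av{[F_x]_x})$ after averaging over $z$. By the Cauchy--Schwarz inequality, it remains to prove:
\begin{equation}\label{eq_moving}
\sum_{x,z}P_{xz}\|(1-T_{xz})\Psi\|_2^2\lesssim r^2\av\D .
\end{equation}
Consider a lattice path from $x$ to $z$. Then $T_{xz}$ is a product of exchanges along edges of this path, each used at most twice. Hence $\|(1-T_{xz})\Psi\|_2\le2\sum_{e\in\text{path}}\|(1-T_e)\Psi\|_2$.

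The walk generated by $-A$ is the image of the free walk on $(\Z/2\ell\Z)^d$ under the folding map onto $B$. Let $\mathsf Z\in\Z^d$ be the displacement of the free walk at time $r^2$. Join each site $\tilde x$ of this torus to $\tilde x+\mathsf Z$ by translates of one path of length $|\mathsf Z|_1$, and fold these paths. As $\tilde x$ varies, a given step of the path covers each edge of $B$ at most $2^d$ times. The left-hand side of \eqref{eq_moving} is thus $O(\E[|\mathsf Z|_1^2]\av\D)=O(r^2\av\D)$.
\end{proof}

The second estimate transfers moment bounds from $\nu$ to $\Psi^2\nu$.

\begin{lemma}\label{lem_moments}
Let $\Psi$ be a normalised function on $\{0,1\}^B$ with $\|\Psi\|_4\le e^p$, where $p\ge2$.
\begin{enumerate}
\item[(i)] For $h\in\R^B$, $\av{(h\cdot\omega)^4}\lesssim p^2|h|^4$.
\item[(ii)] If $p\lesssim\ell^2\alpha^2|B|\log\ell$, then $\av{\sum_x\Phi_x^4}\lesssim K^9\alpha^4|B|$, and every remainder satisfies:
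\[
|\av\Err|\lesssim K^6\alpha^2|B|^{1/2}\av\Xi^{1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p'$ be the conjugate exponent of $p$. By interpolation, $\|\Psi^2\|_{p'}\le\|\Psi\|_4^{4/p}\le e^4$. Thus $\av{|F|}\le e^4\|F\|_p$ for every $F$.

Under $\nu$, the $\omega_x$ are independent, centred and bounded. So $\omega$ is dominated in the convex order by a constant multiple of a standard Gaussian vector $\mathsf g$. For any seminorm $\mathsf n$, Gaussian concentration then gives:
\[
\av{\mathsf n(\omega)^4}^{1/4}\lesssim\|\mathsf n(\omega)\|_{4p}\lesssim\E\,\mathsf n(\mathsf g)+\sqrt p\,\sup_{|h|\le1}\mathsf n(h).
\]
This proves (i). For (ii), take $\mathsf n(h)=|ah|_4$ and use Lemma~\ref{lem_kernel}:
\[
\Big\langle\sum_x\Phi_x^4\Big\rangle\lesssim\alpha^4|B|+p^2R^{-8}\ell^{4-d}\lesssim K^8(\log\ell)^2\alpha^4|B| .
\]
The last claim follows from Lemma~\ref{lem_replace}, as $d\le3$.
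\end{proof}

\section{Lower bound on the energy}\label{sec_lower}

\subsection{The Hamiltonian in a box}

For $w\in[d\gamma/2,2d\gamma]$, let $X=u(A)$, where $u(0)=0$ and $u(\eps)>0$ solves:
\begin{equation}\label{eq_riccati}
\eps u(1+u)=w\big(1-\delta e^{-2r^2\eps}\big),\qquad\eps>0 .
\end{equation}
This matrix is admissible, and:
\[
W:=w-AX-XAX=(1-\delta)w\,\Pi_0+\delta wP^2 .
\]
The diagonal entries of $W$ and $XAX$ are $O(\alpha^2)$. Hence $\Tr(AX)=|B|(w+O(\alpha^2))$. This trace is continuous in $w$, so we can fix $w=d\gamma+O(\alpha^2)$ such that:
\begin{equation}\label{eq_tuning}
\sum_e\gamma_e=d\gamma|B| .
\end{equation}
Define:
\[
H_B=\D+\sum_e\gamma_e\omega_x\omega_y .
\]
The $\gamma_e$ need not be close to $\gamma$ near the boundary. This is harmless for the following reason. Embed $B$ in $\T_N$ and take $\Psi=\Psi_N$. By symmetry, $\av{1-T_e}\ge0$ and $\av{\omega_x\omega_y}$ do not depend on $e$. The box has at most $d|B|$ edges, so \eqref{eq_tuning} gives:
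\begin{equation}\label{eq_localise}
\av{H_B}\le|B|\,\en_N(s)\qquad\text{for }\Psi=\Psi_N .
\end{equation}

The lower bound on $H_B$ will retain a non-negative term $\Res$, for use in Section~\ref{sec_fluct}. Let:
\[
\xi_e=m_e\varphi_e-\bar\varphi_e,\qquad Q=\sum_{k\ne0}\frac{\mathsf e_k\mathsf e_k^{\mathsf T}}{(1+\eps_k/w)^2},\qquad \Res=\frac12\sum_eD_e^2+w|\Pi_0\omega|^2+\xi\cdot Q\xi .
\]

\begin{proposition}\label{prop_lower}
There is $\vartheta>0$, independent of $s$, such that:
\[
H_B\ge\vartheta\Res+|B|(\en_*-C\zeta).
\]
\end{proposition}

Together with \eqref{eq_localise} and Lemma~\ref{lem_J}, this gives the lower bound in Theorem~\ref{theo_energy}. The rest of the section proves the proposition.

\subsection{A first bound}

Let $M=w(1+A/w)^{-1}$.

\begin{lemma}\label{lem_crude}
One has:
\[
H_B\ge\tfrac12\D+\tfrac12\,\omega\cdot M\omega-C\alpha^2|B|,\qquad \Res\lesssim\D+\omega\cdot M\omega+\alpha^2|B| .
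\]
\end{lemma}

\begin{proof}
Let $L\ge1$ be a constant, and use primes for the quantities built from the admissible matrix $X'=w(A+Lw)^{-1}$. Set $M'=w-AX'=Lw^2(A+Lw)^{-1}$. Then $M'\ge M$, $X'AX'\le M'/L$ and $\Tr M'\lesssim\alpha^2|B|$.

Apply \eqref{eq_square} to $2X'$ to get $\frac12\D\ge-\sum_eb'_e-\sum_e(b'_e)^2$. By \eqref{eq_sumb}:
\[
-\sum_eb_e'=\omega\cdot M'\omega-\sum_xM'_{xx}\omega_x^2-\sum_e\gamma'_e\omega_x\omega_y .
\]
Moreover $\sum_e(b'_e)^2\le C_1\,\omega\cdot X'AX'\omega+C\alpha^2|B|$, where $C_1$ depends only on $\rho$. With $L=\max(1,2C_1)$, we obtain:
\[
\tfrac12\D+\sum_e\gamma'_e\omega_x\omega_y\ge\tfrac12\,\omega\cdot M\omega-C\alpha^2|B| .
\]
Since $A(X-X')=M'-W-XAX$, expanding in the $\mathsf e_k$ gives:
\[
\sum_e|\gamma_e-\gamma'_e|\le\Tr(M'+W+XAX)\lesssim\alpha^2|B| .
\]
This proves the first claim.

For the second one, use $\frac12D_e^2\le2(1-T_e)+b_e^2$, $w\Pi_0\le M$ and $Q\le1$. It then suffices to bound $\sum_e\varphi_e^2\lesssim\omega\cdot XAX\omega+\alpha^2|B|$, and $XAX\le2M$.
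\end{proof}

By Lemma~\ref{lem_crude}, we can fix $\vartheta\in(0,\frac12)$ such that $H':=H_B-\vartheta\Res$ satisfies:
\begin{equation}\label{eq_crude}
H'\ge\tfrac38\D+\tfrac14w|\Pi_0\omega|^2-C\alpha^2|B| .
\end{equation}
By \eqref{eq_square}, $H'=(1-\vartheta)\D+V$ for some function $V$. Its lowest eigenvalue $E'$ satisfies $E'\le\nu(H_B1)=0$. It has a normalised eigenvector $\Psi\ge0$ supported on configurations with a fixed number $n$ of particles.

\subsection{Integrability of the ground state}

\begin{lemma}\label{lem_gross}
This eigenvector satisfies $\av\D\lesssim\alpha^2|B|$ and $\log\|\Psi\|_4\lesssim\ell^2\alpha^2|B|\log\ell$.
\end{lemma}

\begin{proof}
For $\sigma\in[2,4]$, let $\Psi_\sigma=\Psi^{\sigma/2}/\|\Psi^{\sigma/2}\|_2$, with associated expectation $\av\cdot_\sigma$. For $c,c'\ge0$:
\[
(c^{\sigma-1}-c'^{\,\sigma-1})(c-c')\ge\frac{4(\sigma-1)}{\sigma^2}(c^{\sigma/2}-c'^{\,\sigma/2})^2\ge\frac34(c^{\sigma/2}-c'^{\,\sigma/2})^2 .
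\]
Testing $H'\Psi=E'\Psi$ against $\Psi^{\sigma-1}$ therefore gives $\av{H'-\frac14\D}_\sigma\le E'\le0$. By \eqref{eq_crude}:
\begin{equation}\label{eq_apriori}
\av{\D+w|\Pi_0\omega|^2}_\sigma\lesssim\alpha^2|B| .
\end{equation}
The case $\sigma=2$ is the first claim.

Let $\nu_n$ be the uniform measure on configurations of $B$ with $n$ particles. The logarithmic Sobolev inequality for the Bernoulli--Laplace model \cite{LY} implies that, uniformly in $n$ and for $\nu_n(F^2)=1$:
\[
\nu_n(F^2\log F^2)\le C\frac{\log|B|}{|B|}\sum_{x,z}\nu_n\big((T_{xz}F-F)^2\big).
\]
Joining $x$ to $z$ one coordinate at a time, as in the proof of \eqref{eq_moving}, bounds the right-hand side by $C\ell^2\log\ell\;\nu_n(F\D F)$. The standard lower bound on binomial probabilities gives:
\[
-\log\nu\Big(\sum_x\eta_x=n\Big)\le\log(|B|+1)+\frac{(n-\rho|B|)^2}{\chi|B|},
\]
and the last term is the value of $|\Pi_0\omega|^2$ on the support of $\Psi$. By \eqref{eq_apriori}, and since $\ell^2\alpha^2|B|\ge K^4$:
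\[
\frac d{d\sigma}\log\|\Psi\|_\sigma=\frac1{\sigma^2}\,\nu(\Psi_\sigma^2\log\Psi_\sigma^2)\lesssim\ell^2\alpha^2|B|\log\ell .
\]
Integrating from $2$ to $4$ concludes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop_lower}}

We first check that $\xi\cdot Q\xi$ is a remainder. It is the sum over $e$ of
\[
\omega_x\big(\tfrac12(\theta-\omega_y)\varphi_e-a_{ex}\big)(Q\xi)_e
\]
and of the same expression with $x,y$ exchanged. The middle factor has $[\,\cdot\,]_x\lesssim\Phi_x$. By \eqref{eq_sums}, the rows of $Q$ have norm $O(R^{-d/2})$. Also $|\xi|\lesssim|\Phi|$, and the bound on the columns of $a$ gives $|T_{xz}\xi-\xi|\lesssim\Phi_x+\Phi_z$. As $r\le R$, it follows that:
\[
[(Q\xi)_e]_x\lesssim R^{-d/2}|\Phi|+\Phi_x+(P\Phi)_x .
\]
Since $R^{-d}|\Phi|^4\le K^d|\Phi|_4^4$ and $|P\Phi|_4\le|\Phi|_4$, the claim follows.

Now insert $AX+XAX=w-W$ in \eqref{eq_identity}. By \eqref{eq_omega}, $\sum_x(W+XAX)_{xx}\omega_x^2$ equals $\Tr(W+XAX)$ up to a remainder. Thus:
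\[
H_B=\frac12\sum_eD_e^2+\omega\cdot W\omega-\Tr(W+XAX)+\sum_e(a_{ex}^2+a_{ey}^2)+\Err .
\]
By \eqref{eq_tuning} and the Cauchy--Schwarz inequality:
\[
\sum_e(a_{ex}^2+a_{ey}^2)\ge\frac12\sum_e\gamma_e^2\ge\frac{d\gamma^2}2|B| .
\]
By Lemma~\ref{lem_J} and \eqref{eq_small}:
\[
\Tr(W+XAX)\le\sum_kj_w(\eps_k)+\delta w\Tr P^2\le|B|\big(J(d\gamma)+C\zeta\big).
\]
Subtracting $\vartheta\Res$, and using $\vartheta+\delta\le1$, we find:
\[
H'\ge|B|(\en_*-C\zeta)+\delta w|P\omega|^2+\Err .
\]
Take the expectation in the ground state of $H'$. Lemmas~\ref{lem_moments} and~\ref{lem_gross} give:
\begin{align*}
|\av\Err|&\le CK^6\alpha^2|B|^{1/2}\Big(|B|(r^2\alpha^2+r^{-d})+\av{|P\omega|^2}\Big)^{1/2}\\
&\le\delta w\av{|P\omega|^2}+C|B|\Big(K^6\alpha^2(r\alpha+r^{-d/2})+\frac{K^{12}\alpha^4}{\delta w}\Big).
\end{align*}
The last term is $O(|B|\zeta)$ by \eqref{eq_small}. Hence $E'\ge|B|(\en_*-C\zeta)$, as claimed.\qed

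\section{Upper bound on the energy}\label{sec_upper}

\subsection{The trial state in a box}

In this section $w=d\gamma$, and the notations of Section~\ref{sec_main} refer to the admissible matrix $X=U:=u_w(A^\circ)$. Define:
\[
\psi=\exp\Big(-\frac12\sum_{x\ne z}U_{xz}\omega_x\omega_z\Big),\qquad\Psi=\frac\psi{\|\psi\|_2}.
\]
Then $T_e\psi=e^{b_e}\psi$. Under $\Psi^2\nu$, the sites of $B\setminus B^\circ$ are independent of everything else and have density $\rho$.

\begin{proposition}\label{prop_upper}
In this state:
\[
\Big\langle\D+\gamma\sum_e\omega_x\omega_y\Big\rangle\le|B|(\en_*+C\zeta),\qquad \max_x|\av{\omega_x}|\lesssim K^4R^{-d/2}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: moments.} By \eqref{eq_sums}:
\begin{equation}\label{eq_U}
|U_{xy}|\lesssim R^{-2}G,\qquad(U^2)_{xx}\lesssim K^4/|B|,\qquad\Tr U^2\lesssim K^4 .
\end{equation}
There is $c_0>0$ such that any symmetric matrix $U'$ of operator norm at most $c_0$ satisfies
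\[
\nu\Big(\exp\Big[-2\sum_{x\ne z}U'_{xz}\omega_x\omega_z\Big]\Big)\le\exp\big[C\Tr (U')^2\big],
\]
see the proof of the Hanson--Wright inequality in \cite{RV}. Write $U=U'+U''$, where $U''\ge0$ collects the eigenvalues larger than $c_0$. Then:
\[
-2\sum_{x\ne z}U''_{xz}\omega_x\omega_z\le2\sum_xU''_{xx}\omega_x^2\lesssim\Tr U''\lesssim\Tr U^2 .
\]
As $\|\psi\|_2\ge1$ by Jensen's inequality, $\log\|\Psi\|_4\lesssim K^4$. Lemma~\ref{lem_moments} therefore applies with $p=CK^4$.

Since $(1-e^b)^2\le b^2\max(1,e^{2b})$, one has $\av{1-T_e}\le\av{b_e^2}\lesssim K^4\alpha^2$. It follows that $\av\Xi\lesssim K^4|B|(r^2\alpha^2+r^{-d})$. By \eqref{eq_small}, every remainder has expectation $O(|B|\zeta)$. Moreover, by \eqref{eq_square} and the inequality $e^b\ge1+b+b^2/2+b^3/6$:
\[
\av{\tfrac12D_e^2}=\av{1-e^{b_e}+b_e+\tfrac12b_e^2}\le\tfrac16\av{|b_e|^3}\lesssim K^6\alpha^3\lesssim\zeta .
\]

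\emph{Step 2: the identity.} The quadratic form $\omega\cdot(AU+UAU)\omega$ equals $w\sum_{x\in B^\circ}\omega_x^2$, plus terms $\omega_x\omega_z$ with $x\notin B^\circ$ and $z\in B^\circ$. These terms have mean zero. Also $w-(AU)_{xx}=(UAU)_{xx}$ on $B^\circ$, and both $(AU)_{xx}$ and $(UAU)_{xx}$ vanish elsewhere. Finally $a_{ex}+a_{ey}=U_{xx}-U_{yy}$. Proposition~\ref{prop_identity} and Step 1 thus give:
\begin{equation}\label{eq_up1}
\Big\langle\D+\sum_e\gamma_e\omega_x\omega_y\Big\rangle\le-\sum_kj_w(\eps_k)+\frac12\sum_e\gamma_e^2+\frac12\sum_e(U_{xx}-U_{yy})^2+C|B|\zeta .
\end{equation}

\emph{Step 3: the couplings.} For a finitely supported $h$ on $\Z^d$, the Cauchy--Schwarz inequality in Fourier space gives:
\[
(\nabla h)_e^2\le|\nabla h|^2\int_{[-\pi,\pi]^d}\frac{2-2\cos k_1}{\eps(k)}\frac{dk}{(2\pi)^d}=\frac{|\nabla h|^2}d .
\]
Hence $(\nabla(A^\circ)^{-1}\nabla^{\mathsf T})_{ee}\le1/d$. As $0\le U\le w(A^\circ)^{-1}$, we obtain:
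\begin{equation}\label{eq_couplings}
0\le\gamma_e\le\gamma,\qquad\sum_e(\gamma-\gamma_e)\le w|B|-\Tr(AU)\lesssim|B|\Big(\frac1{R^2\ell}+\alpha^2\Big).
\end{equation}
In particular $\frac12\sum_e\gamma_e^2\le\frac12d\gamma^2|B|$.

Consider next the edges in direction $1$, along a line with the other coordinates fixed. Put $m=\ell-1$ and $t=x_1-1\in\{0,\dots,m-1\}$. The explicit eigenvectors and the identity $\sin^2(k(t+1))-\sin^2(kt)=\sin k\,\sin(k(2t+1))$ give:
\[
|U_{xx}-U_{yy}|=\frac2m\Big|\sum_{k_1}c(k_1)\sin k_1\,\sin\big(k_1(2t+1)\big)\Big|,\qquad c(k_1)^2\lesssim\ell^{1-d}\sum_{k_2,\dots,k_d}u_w(\eps_k)^2 .
\]
By Parseval's identity on $\Z/2m\Z$, the sum of the squares along the line is $O(|B|^{-1}\sum_k\eps_ku_w(\eps_k)^2)=O(\alpha^2)$. Summing over lines and directions:
\[
\sum_e(U_{xx}-U_{yy})^2\lesssim|B|\alpha^2/\ell\lesssim|B|\zeta .
\]
By Lemma~\ref{lem_J}, the right-hand side of \eqref{eq_up1} is at most $|B|(\en_*+C\zeta)$.

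\emph{Step 4: from $\gamma_e$ to $\gamma$.} Fix $e$ and let $\lambda_x=\sum_{z\notin e}U_{xz}\omega_z$, and similarly for $y$. By \eqref{eq_U} and Lemma~\ref{lem_moments}, $\av{\lambda_x^2}\lesssim K^8R^{-d}$. Given the other sites, the law of $(\eta_x,\eta_y)$ has density proportional to
\[
\exp\big[-2\lambda_x\omega_x-2\lambda_y\omega_y-2U_{xy}\omega_x\omega_y\big].
\]
The conditional mean of $\omega_x\omega_y$ is a Lipschitz function of $U_{xy}$, uniformly in $\lambda_x,\lambda_y$. At $U_{xy}=0$ it factorises and is $O(|\lambda_x\lambda_y|)$. Hence:
\[
|\av{\omega_x\omega_y}|\lesssim R^{-2}G+K^8R^{-d}.
\]
By \eqref{eq_couplings} and \eqref{eq_small}, $\sum_e(\gamma-\gamma_e)\av{\omega_x\omega_y}=O(|B|\zeta)$. This proves the first claim. Conditioning on all sites but $x$ gives the second one in the same way.
\end{proof}

\subsection{Conclusion of the upper bound}

We first adjust the density. Keep $s$ and $\ell$ fixed, and build the trial state with a density $\rho'$ close to $\rho$. Primes denote the corresponding quantities. The mean density of this state in $B$ is continuous in $\rho'$, and equals $\rho'+O(K^4R^{-d/2})$. It is therefore equal to $\rho$ for some $\rho'=\rho+O(K^4R^{-d/2})$. For this choice, $\en_*'=\en_*+O(\zeta)$ by Lemma~\ref{lem_J} and \eqref{eq_small}.

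Fill $\T_N$ with disjoint translates of $B$, leaving out $o(N^d)$ sites, and take the product of the trial states. An edge which is not inside a box contributes nothing to $\av{H'_N}$. The ratio $g=\gamma/\chi=\gamma'/\chi'$ depends only on $s$, and:
\[
H_N-H'_N=2dg(\rho'-\rho)\sum_{x\in\T_N}(\eta_x-\rho')+dg(\rho'-\rho)^2N^d .
\]
The expectation of this difference is $-dg(\rho'-\rho)^2N^d+o(N^d)$. Hence $\av{H_N}\le N^d(\en_*+C\zeta+o_N(1))$.

It remains to fix the number of particles. Let $E(n)=O(N^d)$ be the ground state energy of $H_N$ with $n$ particles, with normalised ground state $\Psi$ for the counting measure. If $c^*$ creates a particle at the origin, then $\|c^*\Psi\|^2=1-n/N^d$ and $\|[H_N,c^*]\|\lesssim1$. Using $c^*\Psi$ as a trial state gives $E(n+1)\le E(n)+C$ for $n/N^d$ close to $\rho$. Removing a particle gives the opposite bound.

In the product state, the density converges in probability to $\rho$ by the law of large numbers. Since $H_N$ conserves the number of particles, $E(n_N)\le\av{H_N}+o(N^d)$. Therefore:
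\begin{equation}\label{eq_upper}
\limsup_{N\to\infty}\en_N(s)\le\en_*+C\zeta .
\end{equation}
With Lemma~\ref{lem_J}, this completes the proof of Theorem~\ref{theo_energy}.\qed

\section{Fluctuations of the biased process}\label{sec_fluct}

We return to the notations of Section~\ref{sec_lower}, and take $\Psi=\Psi_N$. It is enough to prove Theorem~\ref{theo_fluct} along sequences $s\to0$, $N\to\infty$, with $N$ large enough depending on $s$. Below, $o(1)$ refers to such a sequence, and constants may depend on the test functions.

Combining \eqref{eq_localise} and \eqref{eq_upper} with Proposition~\ref{prop_lower} and Lemma~\ref{lem_crude} gives:
\begin{equation}\label{eq_residual}
\av\Res\lesssim|B|\zeta,\qquad\av{\D+\omega\cdot M\omega}\lesssim\alpha^2|B| .
\end{equation}
As $P^2\lesssim R^4r^{-2}M$, it follows that:
\begin{equation}\label{eq_Xi}
\av\Xi\lesssim|B|\big(r^2\alpha^2+r^{-d}+Gr^{-2}\big)\lesssim|B|R^{-1/2}.
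\end{equation}

\subsection{The generator on linear functions}

Let $c_e=T_e\Psi/\Psi$ on the support of $\mu$, and define on $\mathbb L^2(\mu)$:
\[
\G=R^2\sum_{e\subset\T_N}c_e(1-T_e),\qquad\G_B=R^2\sum_{e\subset B}c_e(1-T_e).
\]
These operators are symmetric and $0\le\G_B\le\G$. The biased process, on the time scale $1/s$, has generator $-e^s\G$.

By \eqref{eq_residual} and symmetry, $\av{1-T_e}\lesssim\alpha^2$. Thus $\mu(|c_e-1|)\le\|(1-T_e)\Psi\|_2=o(1)$. Moreover $\gamma|\av{\omega_x\omega_y}|\le|\en_N|+\av{1-T_e}\lesssim\alpha^2$, so that $\av{m_e}=o(1)$. The constant $\beta=\mu(c_e(1+m_e))$ does not depend on $e$, and $\beta=1+o(1)$. By \eqref{eq_omega}, for $h,h'\in\R^B$:
\begin{equation}\label{eq_form}
\mu\big((h'\cdot\omega)\,\G_B(h\cdot\omega)\big)=\beta R^2\,h'\cdot Ah .
\end{equation}

Let $\varrho_e=(\omega_x-\omega_y)D_e\Psi/\Psi$, so that $\mu(\varrho_e^2)\lesssim\av{D_e^2}$. By the definition of $D_e$ and \eqref{eq_omega}:
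\[
(\omega_x-\omega_y)c_e=(\nabla\omega)_e+2(a\omega)_e+2\xi_e-\varrho_e .
\]
Set $\Omega=A(1+2X)$. By \eqref{eq_riccati}, $\Omega^2=A^2+4wA(1-\delta P^2)\ge2wA$. For $h\in\R^B$ we obtain:
\begin{equation}\label{eq_linear}
\G_B(h\cdot\omega)=R^2\,\Omega h\cdot\omega+R^2\,\nabla h\cdot(2\xi-\varrho).
\end{equation}

Fix $f\in C_c^\infty(\R^d)$ and $\lambda\ge0$. Let $Z$ be the set of sites of $B$ at distance at least $\sqrt KR$ from its complement, so that $|Z|\ge|B|/2$. For $z\in Z$, define:
\[
f_z(x)=R^{-d/2}f\Big(\frac{x-z}R\Big),\qquad Y_z=f_z\cdot\omega,\qquad h_z=(R^2\Omega+\lambda)^{-1}(1-\Pi_0)f_z .
\]
The inverse is taken on vectors with zero sum. By translation invariance, $\sqrt\chi\,Y_z$ has the law of $\mathcal Y_0(f)$, and the same time correlations.

\begin{lemma}\label{lem_resolvent}
There is $z\in Z$ such that $(\G_B+\lambda)(h_z\cdot\omega)=Y_z+\mathfrak r_z$, with $\mu(\mathfrak r_z^2)=o(1)$. Moreover, uniformly in $z\in Z$:
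\[
R^2f_z\cdot Ah_z\longrightarrow I_\lambda(f):=\int_{\R^d}\frac{|q|^2|\hat f(q)|^2}{\Omega_\infty(q)+\lambda}\frac{dq}{(2\pi)^d}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq_linear}, $\mathfrak r_z=-f_z\cdot\Pi_0\omega+R^2\nabla h_z\cdot(2\xi-\varrho)$. The vectors $(1+A/w)f_z$ are translates of one vector with $\ell^1$ norm $O(R^{d/2})$. Young's inequality gives, for $h\in\R^B$:
\[
\sum_{z\in Z}(f_z\cdot h)^2\lesssim R^d\,|(1+A/w)^{-1}h|^2 .
\]
Apply this to $h=\Pi_0\omega$ and to $h=(\Omega+\lambda R^{-2})^{-1}\nabla^{\mathsf T}(2\xi-\varrho)$. Expanding in the $\mathsf e_k$ and using $\Omega^2\ge2wA$:
\[
\sum_{z\in Z}\mathfrak r_z^2\lesssim R^d\big(|\Pi_0\omega|^2+R^2\,\xi\cdot Q\xi+R^2|\varrho|^2\big).
\]
The expectation is $O(R^{d+2}\av\Res)=O(|B|K^{-1/2})$ by \eqref{eq_residual}. This proves the first claim.

For the second one, note that $4R^2w\to8d\chi$ and $\delta\to0$. Up to $o(1)$, the quantity of interest is therefore $f_z\cdot\mathsf h(R^2A)f_z$, where:
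\[
\mathsf h(y)=\frac y{\sqrt{y^2+8d\chi y}+\lambda},\qquad\mathsf h(0)=0 .
\]
This function is continuous on $[0,\infty]$, hence a uniform limit of polynomials in $e^{-y}$. So we may replace it by $e^{-ty}$, with $t\ge0$ fixed. A walk started in the support of $f_z$ reaches the boundary of $B$ before time $tR^2$ with probability $o(1)$. As $|f_z|_1|f_z|_\infty\lesssim1$, we may replace $A$ by the Laplacian of $\Z^d$. The convergence to $\int|\hat f|^2e^{-t|q|^2}dq/(2\pi)^d$ is then the central limit theorem for the simple random walk.
\end{proof}

From now on we drop the index $z$, which is always chosen as in the lemma.

\subsection{The covariance}

Take $\lambda=0$. By Lemma~\ref{lem_resolvent} and \eqref{eq_form}, $\mu(Y^2)=I_0(f)+o(1)+o(1)\mu(Y^2)^{1/2}$. Hence:
\begin{equation}\label{eq_static}
\mu(Y^2)\longrightarrow I_0(f).
\end{equation}

Now take $\lambda>0$. For a non-negative symmetric operator $O$ on $\mathbb L^2(\mu)$:
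\[
\mu\Big(Y\frac O{O+\lambda}Y\Big)=\min_F\Big\{\mu\big((Y-F)^2\big)+\frac1\lambda\mu(F\,OF)\Big\}.
\]
Since $\G\ge\G_B$ and $\|\G_B(\G_B+\lambda)^{-1}\|\le1$, Lemma~\ref{lem_resolvent} and \eqref{eq_form} give:
\[
\mu\Big(Y\frac\G{\G+\lambda}Y\Big)\ge\mu\Big(Y\frac{\G_B}{\G_B+\lambda}Y\Big)=\mu\big(Y\,\G_B(h\cdot\omega)\big)+o(1)=I_\lambda(f)+o(1).
\]
For the converse, choose $F=f'_z\cdot\omega$ with $f'\in C_c^\infty(\R^d)$. Then $\G F=\G_BF$. By \eqref{eq_static} and \eqref{eq_form}:
\[
\limsup\mu\Big(Y\frac\G{\G+\lambda}Y\Big)\le\int_{\R^d}|q|^2\Big(\frac{|\hat f-\hat f'|^2}{\Omega_\infty}+\frac{|\hat f'|^2}\lambda\Big)\frac{dq}{(2\pi)^d}.
\]
The right-hand side is continuous in $f'\in\mathbb H^1(\R^d)$. It equals $I_\lambda(f)$ at $\hat f'=\lambda\hat f/(\Omega_\infty+\lambda)$. By density, $\mu(Y\G(\G+\lambda)^{-1}Y)\to I_\lambda(f)$ for each $\lambda>0$.

The constants and the functions $y/(y+\lambda)$ span a dense subspace of $C([0,\infty])$. The spectral measure of $\G$ for the vector $Y$ therefore converges weakly to the image under $\Omega_\infty$ of the measure
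\[
\frac{|q|^2|\hat f(q)|^2}{\Omega_\infty(q)}\frac{dq}{(2\pi)^d}.
\]
Integrating $y\mapsto\exp(-|t|e^sy)$ proves the first claim of Theorem~\ref{theo_fluct} for $f'=f$. The general case follows by reversibility and polarisation.

\subsection{Gaussianity}

We check Stein's identity \cite{Stein}. Take $\lambda=0$, and let $F:\R\to\R$ be bounded with two bounded continuous derivatives. Set $\kappa_e=R^2(\nabla f_z)_e(\nabla h_z)_e$. One has:
\[
|\nabla f_z|\lesssim R^{-1},\qquad|\nabla f_z|_\infty\lesssim R^{-1-d/2},\qquad R^2|\nabla h_z|\lesssim R .
\]
Thus $|\kappa|_1\lesssim1$ and $|\kappa|^2\lesssim R^{-d}$, while $\sum_e\kappa_e\to I_0(f)$ by Lemma~\ref{lem_resolvent}. The same lemma and a Taylor expansion of $F(Y)-T_eF(Y)$ give:
\begin{align*}
\mu\big(YF(Y)\big)&=\mu\big(F(Y)\,\G_B(h\cdot\omega)\big)+o(1)=\sum_e\kappa_e\,\mu\big(c_e(1+m_e)F'(Y)\big)+o(1)\\
&=I_0(f)\,\mu\big(F'(Y)\big)+\Big\langle\sum_e\kappa_em_eF'(Y)\Big\rangle+o(1).
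\end{align*}
Recall that $m_e=\frac12\omega_x(\theta-\omega_y)+\frac12\omega_y(\theta-\omega_x)$. Also $[F'(Y)]_x\lesssim1+r^{d/2}|f_z|_\infty\lesssim1$. By Lemma~\ref{lem_replace} and \eqref{eq_Xi}, the last expectation is $O(|\kappa|\av\Xi^{1/2})=O(K^{d/2}R^{-1/4})=o(1)$.

By \eqref{eq_static}, the laws of $Y$ are tight and uniformly integrable. Any limit point satisfies $\E[YF(Y)]=I_0(f)\E[F'(Y)]$ for all such $F$, and is therefore Gaussian with variance $I_0(f)$. This completes the proof of Theorem~\ref{theo_fluct}.\qed

\appendix
\section{The spin-wave integral}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem_J}]
The bound $J(w)\le\int\min(w,w^2/\eps)\lesssim\alpha^2$ is immediate; integrals are with respect to $dk/(2\pi)^d$. The function $j_w$ increases in $w$, while $j_w/w^2=\eps^{-1}(1+u_w)^{-2}$ decreases. This gives the Lipschitz bound.

The map $k\mapsto j_w(\eps(k))$ decreases in each coordinate on $[0,\pi]^d$. For an integer $m$, its sum over $\frac\pi m\{1,\dots,m-1\}^d$ is thus at most $m^dJ(w)$, and its sum over $\frac\pi m\{0,\dots,m-1\}^d$ is at least $m^dJ(w)$. For $m\in\{\ell-1,\ell\}$, the two sums differ by:
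\[
\sum_{k:\ \exists i,\ k_i=0}j_w(\eps_k)\lesssim wK^{d-1}\log\ell\lesssim|B|\zeta .
\]
Also $(\ell^d-(\ell-1)^d)J(w)\lesssim|B|\alpha^2/\ell\lesssim|B|\zeta$. This proves the second claim.

For the last one, let $w=d\gamma$ and $\Omega=\sqrt{\eps^2+4w\eps}$. Then $\eps^2+4\gamma v\eps=\Omega^2-2\gamma\eps^2$ and $\frac12(\Omega-\eps)=w-j_w$. As $\eps\le\Omega\lesssim1$, Taylor's formula gives:
\[
\en_{\rm sw}(\gamma)=w-J(w)-\frac\gamma2\int\frac{\eps^2}\Omega-\frac{\gamma^2}4\int\frac{\eps^4}{\Omega^3}+O(\gamma^3).
\]
Now $\eps^2/\Omega=\eps-2w+O(\min(w,w^2/\eps))$, $\eps^4/\Omega^3=\eps+O(w)$ and $\int\eps=2d$. Hence $\en_{\rm sw}(\gamma)=-J(w)+\frac12d\gamma^2+O(\gamma\alpha^2)$, and $\gamma\alpha^2\lesssim\zeta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro}]
One has $j_w(\eps)=wj_1(\eps/w)$, where $j_1(y)=1-\frac12(\sqrt{y^2+4y}-y)$. Also $0\le y^{-1}-j_1(y)\lesssim\min(y^{-1},y^{-2})$. Rescale $k=\sqrt w\,q$ and let $w\to0$. Dominated convergence gives:
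\begin{align*}
d=1:&\qquad w^{-3/2}J(w)\to\int_\R j_1(q^2)\frac{dq}{2\pi}=\frac4{3\pi},\\
d=3:&\qquad w^{-5/2}\big(w^2G_0-J(w)\big)\to\int_{\R^3}\big(|q|^{-2}-j_1(|q|^2)\big)\frac{dq}{(2\pi)^3}=\frac{16}{15\pi^2}.
\end{align*}
For $d=2$, splitting the integral at $|k|=\sqrt w$ gives $J(w)=\frac{w^2}{4\pi}\log\frac1w+O(w^2)$. Substitute $w=d\gamma$ and $\gamma=2\chi s+O(s^2)$ in \eqref{eq_J}, and use Theorem~\ref{theo_energy}, Lemma~\ref{lem_J} and \eqref{eq_Lambda}.
\end{proof}

\end{document}
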